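\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The Critical Window for Noise Sensitivity\\ of Wigner Eigenvectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an $N\times N$ real symmetric Wigner matrix in which $k$ randomly chosen entries are resampled. Let $\gamma_\alpha$ be the classical location of the $\alpha$-th eigenvalue and set $k_\alpha=\pi^2N/(4-\gamma_\alpha^2)$. We prove that the $\alpha$-th eigenvector is asymptotically unchanged if and only if $k\ll k_\alpha$, and asymptotically orthogonal to the original one if and only if $k\gg k_\alpha$. This holds for every index $\alpha$, from the edge to the bulk. For $k\sim sk_\alpha$ we prove that the overlaps between old and new eigenvectors converge in distribution. The limit does not depend on the law of the entries, and it is the same for all indices whose distance to the edge diverges.
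\end{abstract}

\section{Introduction}

A function of many independent random variables is noise sensitive if resampling a small fraction of the variables produces an almost uncorrelated value \cite{BKS}. Eigenvectors of random matrices are a natural example. Chatterjee \cite{Cha} showed that the top eigenvector of the Gaussian Unitary Ensemble decorrelates under the Ornstein--Uhlenbeck flow after a time much larger than $N^{-1/3}$. Bordenave, Lugosi, and Zhivotovskiy \cite{BLZ} studied Wigner matrices in which $k$ random entries are resampled. They proved that the top eigenvector decorrelates if $k\gg N^{5/3}$, and that it barely moves if $k\le N^{5/3}(\log N)^{-C\log\log N}$. Analogues for sparse matrices and for sample covariance matrices were obtained in \cite{BL,Wan}. Recently, Zhu and Kunisky \cite{ZK} gave sufficient conditions for the decorrelation of an arbitrary eigenvector, allowing inhomogeneous variances and more general resampling schemes. Other perturbations are treated in \cite{CEHK,BCEHK}.

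These results on resampling describe the two sides of a transition. To our knowledge, the transition itself has not been described for any eigenvector. Its exact order in $k$ has also remained open, even for the top eigenvector.

In this paper we answer both questions for all eigenvectors of a real symmetric Wigner matrix. We locate the threshold without logarithmic loss, and we prove that the overlaps have a universal limit in the critical window. Our starting point is the method of Knowles and Yin \cite{KY}. They expressed an individual eigenvector through the Green function on a scale below the eigenvalue spacing, and then compared two ensembles entry by entry. Their comparison needs two matching moments at the edge and four in the bulk. We show that, for overlaps, two moments suffice throughout the spectrum.

\subsection{Setup}

Let $H=(h_{ab})_{a,b=1}^N$ be a real symmetric matrix whose entries $(h_{ab})_{a\le b}$ are independent and centred. We call $H$ a Wigner matrix if it satisfies the following two assumptions.
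\begin{description}
\item[(A)] $\E h_{ab}^2=1/N$ for $a\ne b$, and $\E h_{aa}^2=\sigma^2/N$ for a fixed $\sigma\ge0$.
\item[(B)] For every $q$ there is a constant $C_q$ such that $\E|\sqrt N h_{ab}|^q\le C_q$ for all $a,b,N$.
\end{description}
The entries may be discrete and need not be identically distributed. We write $\lambda_1\le\dots\le\lambda_N$ for the eigenvalues and $u_1,\dots,u_N$ for an orthonormal eigenbasis, chosen as a fixed measurable function of the matrix.

Order the $N(N+1)/2$ positions $a\le b$ uniformly at random. Let $H^{[k]}$ be the symmetric matrix obtained by replacing the entries in the first $k$ positions with independent copies, and let $u^{[k]}_\alpha$ denote its eigenvectors.

Let $\varrho(E)=\frac1{2\pi}\sqrt{(4-E^2)_+}$, and define $\gamma_\alpha$ by $\int_{-2}^{\gamma_\alpha}\varrho=(\alpha-\frac12)/N$. With $\hat\alpha=\min\{\alpha,N+1-\alpha\}$, the eigenvalue spacing and the critical number of entries are
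\begin{equation}
\Delta_\alpha:=\frac1{N\varrho(\gamma_\alpha)}\asymp N^{-2/3}\hat\alpha^{-1/3},
\qquad
k_\alpha:=\frac{N^3\Delta_\alpha^2}{4}=\frac{\pi^2N}{4-\gamma_\alpha^2}\asymp N^{5/3}\hat\alpha^{-2/3}.
\end{equation}
Replacing $H$ with $-H$ if necessary, we may assume $\alpha\le(N+1)/2$.

Our reference model is the Gaussian Orthogonal Ensemble (GOE), which has Gaussian entries and $\sigma^2=2$. We denote by $(V(t))_{t\ge0}$ the stationary Ornstein--Uhlenbeck process whose marginals are GOE and whose entries have time correlation $e^{-t/2}$.

\subsection{Results}

\begin{theorem}[The threshold]\label{thm:threshold}
There are constants $C,c>0$ such that, for large enough $N$, all $\alpha$, and all $1\le k\le N(N+1)/2$,
\begin{equation}
1-C\Bigl(\frac{k}{k_\alpha}\Bigr)^{1/2}-N^{-c}\;\le\;\E\langle u_\alpha,u^{[k]}_\alpha\rangle^2\;\le\;C\Bigl(\frac{k}{k_\alpha}\Bigr)^{-1/3}+N^{-c}.
\end{equation}
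\end{theorem}

\begin{theorem}[The critical window]\label{thm:window}
Let $\alpha=\alpha_N\le(N+1)/2$ and $k=k_N$ satisfy
\[
\alpha\to\mathfrak a\in\{1,2,\dots\}\cup\{\infty\},\qquad k/k_\alpha\to s\in(0,\infty).
\]
Then the finite-dimensional distributions of the array $\bigl(\langle u_{\alpha+i},u^{[k]}_{\alpha+j}\rangle^2\bigr)_{i,j>-\mathfrak a}$ converge to a limit that depends only on $\mathfrak a$ and $s$. The function
\[
\Phi_{\mathfrak a}(s):=\lim_{N\to\infty}\E\langle u_\alpha,u_\alpha^{[k]}\rangle^2
\]
is the Laplace transform of a probability measure on $(0,\infty)$. In particular, it decreases strictly from $1$ to $0$.
\end{theorem}

\begin{corollary}\label{cor}
For any sequences $\alpha$ and $k$, the overlap $|\langle u_\alpha,u_\alpha^{[k]}\rangle|$ tends to $1$ in probability if and only if $k/k_\alpha\to0$. It tends to $0$ in probability if and only if $k/k_\alpha\to\infty$.
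\end{corollary}

\begin{remark}\label{rem:airy}
The limit in Theorem \ref{thm:window} is constructed in Section \ref{sec:goe} by running the eigenvector flow \eqref{flow} in an infinite system of eigenvalue trajectories. For $\mathfrak a=\infty$ this system is Dyson's model started from the Palm measure of the $\mathrm{Sine}_1$ process. For $\mathfrak a<\infty$ it is the line ensemble $(\cA_j)$ of (G3) below. In that case, if $k/N^{5/3}\to r/4\in(0,\infty)$, then
\begin{equation}\label{airy}
\E\langle u_{\mathfrak a},u_{\mathfrak a}^{[k]}\rangle^2\longrightarrow\frac12\,\frac{\dd}{\dd r}\,\E\bigl(\cA_{\mathfrak a}(r)-\cA_{\mathfrak a}(0)\bigr)^2 .
\end{equation}
\end{remark}

\begin{remark}
We do not claim that the exponents $1/2$ and $1/3$ in Theorem \ref{thm:threshold} are optimal. We do not treat complex entries or the inhomogeneous models of \cite{ZK}.
\end{remark}

Both theorems rest on a comparison with the Gaussian model. Let $H^{(p)}$ be obtained from $H$ by resampling each entry $h_{ab}$, $a\le b$, independently with probability $p$. For symmetric matrices $M,M'$ and a fixed integer $\ell\ge0$, set
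\[
O(M,M'):=\bigl(\langle u_i(M),u_j(M')\rangle^2\bigr)_{|i-\alpha|,|j-\alpha|\le\ell},
\]
where only indices in $\{1,\dots,N\}$ are retained.

\begin{theorem}[Two-moment comparison]\label{thm:comp}
There is a $\delta>0$ such that the following holds for every $\ell$ and every smooth function $\theta$ that is bounded together with each of its derivatives. For large enough $N$, all $\alpha$, and all $p\le N^{1+\delta}\Delta_\alpha^2$, we have
\[
\bigl|\E\theta\bigl(O(H,H^{(p)})\bigr)-\E\theta\bigl(O(V(0),V(t))\bigr)\bigr|\le N^{-\delta},\qquad\text{where } e^{-t/2}=1-p.
\]
\end{theorem}

\subsection{Outline of the proof}

In a first step (Section \ref{sec:reg}) we replace each eigenprojection with an energy integral of $\im G(E+\ii\eta)$, where $\eta\ll\Delta_\alpha$. The correct index is selected by a smoothed counting function. This is the idea of \cite{KY}, and our regularized eigenvalues are a variant of those in \cite{LLM}.

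In a second step (Section \ref{sec:comp}) we interpolate between the resampled pair and the Gaussian pair. Two kinds of terms arise. Those produced by the resampling carry a factor $p$, and power counting suffices for them. Those produced by the third and fourth cumulants of $H$ are, in the bulk, of apparent size $N^{1/2}$ and $1$. As in \cite{KY}, the third cumulant is negligible because an index occurs an odd number of times. For the fourth cumulant we use three symmetries of our observable. It is invariant under rotations and under shifts $H\mapsto H+c$. It is also almost invariant under rescaling one row and column of $H-\gamma_\alpha$. Integration by parts turns these symmetries into linear relations, which reduce the fourth-order term to derivatives along the shift, and these vanish. Loop equations were used to cancel terms in edge comparison arguments in \cite{LS,HY}. They give a different route to bulk universality in \cite{BH}.

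In a third step (Section \ref{sec:goe}) we analyse the Gaussian model. Here no logarithm may be lost, so rigidity estimates do not suffice. We use instead the monotonicity of the gaps of Dyson Brownian motion, which goes back to Tsai \cite{Tsa}, together with log-concavity and reversibility. Section \ref{sec:end} completes the proofs.

\medskip\noindent{\bf Conventions.} An event holds \emph{with high probability} if, for every $D$, its probability exceeds $1-N^{-D}$ for large $N$. Constants may depend on $\sigma$, the $C_q$, $\ell$, and $\theta$, but not on $N$, $\alpha$, or $p$. In factors $N^{C\delta}$ the constant $C$ is absolute, and $\delta$ is chosen small in terms of it. We abbreviate
\[
\gamma=\gamma_\alpha,\qquad\Delta=\Delta_\alpha,\qquad\Psi=\varrho(\gamma)=(N\Delta)^{-1},\qquad\kappa=N\Delta^2 .
\]
Note that $\Delta\le C\Psi^2$, $\Delta\le CN^{-2/3}$, and $\kappa\le CN^{-1/3}$.

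\section{Regularized eigenvectors and eigenvalue gaps}

\subsection{Local semicircle law and regularization}\label{sec:reg}

Let $G(z)=(H-z)^{-1}$, $m(z)=N^{-1}\tr G(z)$, and $m_{sc}(z)=\frac12(-z+\sqrt{z^2-4})$. The following result is proved in \cite{EYY,EKYY}. Our matrices satisfy the normalization used there after multiplication by a factor $1+O(N^{-1})$, which does not affect the statement.

\begin{theorem}[Local semicircle law and rigidity]\label{thm:lsc}
Fix $\e>0$. With high probability, $|\lambda_j-\gamma_j|\le N^\e\Delta_j$ for all $j$, and for all $z=E+\ii y$ with $|E|\le3$ and $N^{-1+\e}\le y\le1$ we have
\[
|m(z)-m_{sc}(z)|\le\frac{N^\e}{Ny},\qquad
\max_{a,b}|G_{ab}(z)-\delta_{ab}m_{sc}(z)|\le N^\e\biggl(\sqrt{\frac{\im m_{sc}(z)}{Ny}}+\frac1{Ny}\biggr).
\]
\end{theorem}

We work with the scales
\[
\omega:=N^\delta\Delta,\qquad\eta:=N^{-10\delta}\Delta,\qquad I=[E_-,E_+]:=[\gamma-\omega,\gamma+\omega].
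\]

\begin{lemma}\label{lem:G}
With high probability, for all $E\in I$,
\begin{gather}
|m(E+\ii\omega)+\gamma/2|\le N^\delta\Psi,\label{m}\\
\max_{a,b}|G_{ab}(E+\ii\eta)|\le N^{12\delta},\qquad\max_a\im G_{aa}(E+\ii\eta)\le N^{12\delta}\Psi.\label{good}
\end{gather}
\end{lemma}

\begin{proof}
For $z=E+\ii\omega$ we have $|z^2-4|\le C\Psi^2+C\omega\le CN^\delta\Psi^2$, and hence $|m_{sc}(z)+\gamma/2|\le CN^{\delta/2}\Psi$. Theorem \ref{thm:lsc} now gives \eqref{m}, as well as $\im G_{aa}(z)\le N^\delta\Psi$ and $|G_{ab}(z)|\le1+N^\delta\Psi$. To descend from $\omega$ to $\eta$, use that $y\im G_{aa}(E+\ii y)$ increases with $y$ and that $|\partial_yG_{ab}|\le y^{-1}\max_c\im G_{cc}$.
\end{proof}

Let $\cN(E)$ be the number of eigenvalues in $(-\infty,E]$. Its smoothed version is the increasing function
\[
\cN_\eta(E):=\sum_j\Bigl(\frac12+\frac1\pi\arctan\frac{E-\lambda_j}{\eta}\Bigr)+\frac{N\eta\gamma}{2\pi}.
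\]
Fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,\frac13]$ and $1$ on $[\frac23,\infty)$. For $|j-\alpha|\le\ell+1$ define
\begin{equation}\label{reg}
\tilde\lambda_j:=E_-+\int_I\chi\bigl(j-\cN_\eta(E)\bigr)\,\dd E,\qquad
\Pi_j:=\frac1\pi\int_I\chi'\bigl(j-\cN_\eta(E)\bigr)\im G(E+\ii\eta)\,\dd E .
\end{equation}

\begin{lemma}\label{lem:reg}
With high probability the following hold for all $|j-\alpha|\le\ell+1$.
\begin{itemize}
\item[(i)] $\cN_\eta(E_-)<j-\frac23$ and $\cN_\eta(E_+)>j-\frac13$.
\item[(ii)] $|\tilde\lambda_j-\lambda_j|\le N^{-4\delta}\Delta$.
\item[(iii)] If $\min_{l\ne j}|\lambda_l-\lambda_j|\ge N^{-\delta}\Delta$, then $\Pi_j-u_ju_j^T$ has trace norm at most $CN^{-10\delta}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E\in I$ and $d_l=\lambda_l-E$. The imaginary part of \eqref{m} gives
\begin{equation}\label{count}
\sum_l\frac{\omega^2}{d_l^2+\omega^2}\le N^{2\delta}.
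\end{equation}
Away from the spectrum we have $\cN_\eta(E)-\cN(E)=\frac1\pi\sum_l\arctan(\eta/d_l)+N\eta\gamma/2\pi$. Moreover,
\[
\Bigl|\arctan\frac\eta d-\frac{\eta d}{d^2+\omega^2}\Bigr|\le\frac{C\eta}{\min\{|d|,\omega\}}\,\frac{\omega^2}{d^2+\omega^2}.
\]
By \eqref{count} and the real part of \eqref{m}, we therefore have $|\cN_\eta(E)-\cN(E)|\le CN^{-\delta}$ whenever $\min_l|d_l|\ge N^{3\delta}\eta$. By \eqref{count}, every subinterval of $I$ of length $N^{6\delta}\eta$ contains such a point $E$.

Rigidity gives $|\lambda_j-\gamma|\le\omega/2$. Choose such a point on each side of $\lambda_j$. Since $\cN_\eta$ is increasing, we obtain (i), and we find that $\chi(j-\cN_\eta(E))=\mathbf 1(E<\lambda_j)$ for all $E\in I$ with $|E-\lambda_j|\ge N^{6\delta}\eta$. This proves (ii).

The matrix $\Pi_j$ is nonnegative and diagonal in the eigenbasis of $H$. Since $\cN_\eta'=\frac1\pi\tr\im G$, (i) implies $\tr\Pi_j=1$. Under the assumption of (iii), \eqref{count} gives
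\[
\sum_{l\ne j}\langle u_l,\Pi_ju_l\rangle\le C\int_{|E-\lambda_j|\le N^{6\delta}\eta}\,\sum_{l\ne j}\frac{\eta}{d_l^2}\,\dd E
\le CN^{6\delta}\eta^2\,\frac{N^{2\delta}}{(N^{-\delta}\Delta)^2}=CN^{-10\delta}.\qedhere
\]
\end{proof}

\subsection{Gaps of the GOE at a fixed index}

We use three known results on the GOE.
\begin{description}
\item[(G1)] If $\hat\jmath\to\infty$, then $(\lambda_j-\gamma_j)/(\hat\jmath\,\Delta_j)\to0$ in probability. This is a weak consequence of the central limit theorems in \cite{OR}.
\item[(G2)] If $N^{2/3}(2-|E_N|)\to\infty$, then the points $N\varrho(E_N)(\lambda_j-E_N)$ converge in law to the $\mathrm{Sine}_1$ process, a stationary simple point process of intensity one \cite{VV}.
\item[(G3)] The processes $r\mapsto N^{2/3}\bigl(\lambda_j(V(N^{-1/3}r))+2\bigr)$, $j=1,2,\dots$, converge jointly in finite-dimensional distributions to processes $\cA_j$. At each fixed time these are almost surely distinct \cite{Sod,Lan}.
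\end{description}
We also use standard properties of log-concave laws. Their marginals are log-concave, and a tight family of them has uniformly bounded moments. A nonnegative log-concave random variable $Y$ satisfies $\E Y^2\le2(\E Y)^2$ and $\P(Y\le\e\,\E Y)\le C\e$; see \cite{Lat}. The GOE eigenvalue density is log-concave on $\{\lambda_1<\dots<\lambda_N\}$.

For a finite integer interval $J$ and $\kappa\ge0$, consider Dyson Brownian motion
\begin{equation}\label{dbm}
\dd x_j=\sqrt2\,\dd B_j+\sum_{l\in J\setminus\{j\}}\frac{\dd s}{x_j-x_l}-\frac\kappa2x_j\,\dd s\qquad(j\in J).
\end{equation}
It has a unique strong solution without collisions, and it describes the eigenvalues of a symmetric matrix Ornstein--Uhlenbeck process, or of a matrix Brownian motion if $\kappa=0$ \cite[Section 4.3]{AGZ}. We write $g_j=x_{j+1}-x_j$. The next lemma is a finite version of the monotonicity used in \cite{Tsa}.

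\begin{lemma}\label{lem:mono}
Let $x$ and $x'$ solve \eqref{dbm} with the same Brownian motions and with parameters $J\supset J'$ and $\kappa\ge\kappa'$. If $g_j\le g'_j$ for all gaps of $J'$ at time zero, then the same holds at all times.
\end{lemma}

\begin{proof}
The drift of $g_j$ is
\[
\frac2{g_j}-g_j\Bigl(\frac\kappa2+\sum_{l\in J\setminus\{j,j+1\}}\frac1{(x_l-x_j)(x_l-x_{j+1})}\Bigr).
\]
It is nondecreasing in every other gap, and it increases when particles are removed or $\kappa$ is lowered. The noise cancels in $e=g'-g$. By the mean value theorem, $\dot e=A(s)e+f(s)$, where $f\ge0$ and $A$ is continuous with nonnegative off-diagonal entries. Hence $e$ remains nonnegative.
\end{proof}

Let $\mu^n_1<\dots<\mu^n_n$ be the eigenvalues of $\sqrt n$ times a GOE matrix of size $n$. Their law is the equilibrium of \eqref{dbm} with $\kappa=1$. Letting $s\to\infty$ in Lemma \ref{lem:mono}, we find the stochastic domination of random vectors
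\begin{equation}\label{sandwich}
\bigl(\mu^{n+L}_{j+l+1}-\mu^{n+L}_{j+l}\bigr)_{1\le j<n}\preceq\bigl(\mu^n_{j+1}-\mu^n_j\bigr)_{1\le j<n}\qquad(0\le l\le L).
\end{equation}
This allows us to bound a statistic at a fixed index from both sides by averages over many indices.

\begin{lemma}\label{lem:gaps}
For the GOE and all $i<j$ we have
\begin{equation}\label{gapbounds}
\E(\lambda_j-\lambda_i)\asymp\sum_{l=i}^{j-1}\Delta_l,\qquad
\P\bigl(\lambda_j-\lambda_i\le\e\,\E(\lambda_j-\lambda_i)\bigr)\le C\e^2 .
\end{equation}
If $\hat\alpha\to\infty$, then $\E(\lambda_{\alpha+1}-\lambda_\alpha)/\Delta\to1$. Moreover, $((\lambda_{\alpha+j}-\lambda_\alpha)/\Delta)_j$ then converges in finite-dimensional distributions to the ordered points $(\xi_j)_{j\in\mathbb Z}$, with $\xi_0=0$, of the Palm measure of $\mathrm{Sine}_1$.
\end{lemma}

\begin{proof}
Suppose first that $\alpha\to\infty$ with $\alpha\le(N+1)/2$. Fix a small $\e>0$ and set $L=\lfloor\e\alpha\rfloor$. Summing \eqref{sandwich} over $l$ gives
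\[
\E\bigl(\mu^{N+L}_{\alpha+L+1}-\mu^{N+L}_\alpha\bigr)\le(L+1)\,\E\bigl(\mu^N_{\alpha+1}-\mu^N_\alpha\bigr)\le\E\bigl(\mu^{N-L}_{\alpha+1}-\mu^{N-L}_{\alpha-L}\bigr).
\]
By log-concavity, (G1) also holds in $L^1$. The classical spacing changes by a factor $1+O(\e)$ when the size and the index change by $O(L)$. Both outer terms therefore equal $(1+O(\e)+o(1))L\sqrt N\Delta$, which proves the convergence of the mean gap. For bounded $\alpha$, (G3) and log-concavity show that the mean gap is of order $\Delta$. Passing to subsequences, we obtain the first estimate in \eqref{gapbounds}.

The eigenvalue density remains log-concave after division by $\lambda_j-\lambda_i$. Hence $\lambda_j-\lambda_i$ is the size-biased version of a log-concave variable $Y$. Its mean is $\E Y^2/\E Y\le2\E Y$, and
\[
\P(\lambda_j-\lambda_i\le\e\,\E Y)=\frac{\E\,Y\mathbf 1(Y\le\e\,\E Y)}{\E Y}\le C\e^2.
\]
This proves the second estimate in \eqref{gapbounds}.

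For the last claim, let $f$ be a function of finitely many consecutive gaps with values in $[0,1]$. Assume that $f$ is nondecreasing in each gap and Lipschitz in the logarithms of the gaps. Such functions determine convergence in law. Let $f_j$ be the value of $f$ on the gaps around $\lambda_j$, measured in units of $\Delta_j$. By \eqref{sandwich}, $\E f_\alpha$ lies, up to $O(\e)$, between two averages of the form
\[
A(f)=\frac1{L+1}\sum_{j=j_0}^{j_0+L}\E f_j,\qquad j_0\in\{\alpha,\alpha-L\},
\]
for the GOE of size $n=N\pm L$. In the rest of the proof, $\lambda_j$ and $\gamma_j$ refer to this size.

Let $\phi\ge0$ be a Lipschitz function on $\R$ with compact support and integral one. Set $X_E=\sum_j\phi(n\varrho(E)(\lambda_j-E))f_{j,E}$, where $f_{j,E}$ is defined like $f_j$ but with the unit $1/(n\varrho(E))$. Let $T$ be the interval between the classical locations with indices $j_0+\lceil\e L\rceil$ and $j_0+L-\lceil\e L\rceil$. By (G1), on an event $\Omega$ of probability $1-o(1)$, only indices $j_0\le j\le j_0+L$ contribute to $X_E$ for $E\in T$. On $\Omega$ we therefore have
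\[
\int_TX_E\,n\varrho(E)\,\dd E\le\sum_{j=j_0}^{j_0+L}f_j+C\e L .
\]
By (G2), Fatou's lemma, and the definition of the Palm measure, $\liminf_N\inf_{E\in T}\E\,\mathbf 1_\Omega X_E\ge\E f(\xi)$. Thus $\liminf A(f)\ge\E f(\xi)-C\e$. This bound did not use the monotonicity of $f$, so it also applies to $1-f$. Letting $\e\to0$ concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:comp}}\label{sec:comp}

For a pair $(H,H')$ of symmetric matrices, we use a prime for quantities associated with $H'$. Let $X$ be the vector formed by the numbers
\[
\tr\Pi_i\Pi'_j,\qquad(\tilde\lambda_i-\tilde\lambda_j)/\Delta,\qquad(\tilde\lambda'_i-\tilde\lambda'_j)/\Delta\qquad(|i-\alpha|,|j-\alpha|\le\ell+1).
\]
Let $F=\theta(X)$, where in this section $\theta$ may depend on $N$, subject to $|\nabla^n\theta|\le C_nN^{n\delta}$ for all $n\ge0$.

\begin{proposition}\label{prop:gfc}
If $p\le N^\delta\kappa$ and $e^{-t/2}=1-p$, then
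\[
\bigl|\E F(H,H^{(p)})-\E F(V(0),V(t))\bigr|\le N^{-1/6+C\delta}.
\]
\end{proposition}

Before proving the proposition, we deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Apply Proposition \ref{prop:gfc} to a smooth cutoff function of $N^\delta(\tilde\lambda_{j+1}-\tilde\lambda_j)/\Delta$. By Lemma \ref{lem:reg} (ii) and \eqref{gapbounds}, we obtain
\[
\P(\lambda_{j+1}-\lambda_j\le N^{-\delta}\Delta)\le CN^{-2\delta}
\]
for every gap adjacent to an index within distance $\ell$ of $\alpha$. This holds for all four matrices in the theorem. By Lemma \ref{lem:reg} (iii), outside an event of probability $CN^{-2\delta}$ we have
\[
|\tr\Pi_i\Pi_j'-\langle u_i,u_j'\rangle^2|\le CN^{-10\delta}\qquad(|i-\alpha|,|j-\alpha|\le\ell).
\]
A second application of Proposition \ref{prop:gfc} finishes the proof.
\end{proof}

\subsection{Derivatives of the observable}

Let $E^{ab}=e_ae_b^T+e_be_a^T$. We denote by $\partial_{ab}$ the derivative in the direction $(E^{ab},E^{ab})$, and by $\partial'_{ab}$ the derivative in the direction $(0,E^{ab})$. Set $w_{ab}=h'_{ab}-h_{ab}$. For $a\ne b$, these operators are the partial derivatives in the coordinates $(h_{ab},w_{ab})$. For $a=b$ they are twice the partial derivatives. Define the vector field
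\begin{equation}
\cL_{ab}:=\sum_c(H-\gamma)_{bc}\,\partial_{ac}+\sum_cw_{bc}\,\partial'_{ac}.
\end{equation}
It generates the map $M-\gamma\mapsto S(M-\gamma)S^T$, with $S=1+\e e_ae_b^T$, applied to both matrices. Since $F$ is invariant under simultaneous orthogonal conjugation,
\begin{equation}\label{rot}
(\cL_{ab}-\cL_{ba})F=0.
\end{equation}

We call a matrix \emph{good} if it satisfies \eqref{good} for all $E\in I$ with $N^{13\delta}$ in place of $N^{12\delta}$. Suppose that a matrix satisfies \eqref{good}. Then it remains good after adding $xE^{ab}$ with $|x|\le4N^{-1/2+\delta}$. This follows from the resolvent identity and from $\im G_{cc}=\eta\|Ge_c\|^2$.

\begin{lemma}\label{lem:der}
Let $R$ be a product of $n\le12$ operators $\partial_{cd}$ or $\partial'_{cd}$. If $H$ and $H'$ are good, then
\begin{equation}\label{der}
|RF|\le N^{C\delta}\Psi\quad(n\ge1),\qquad|R\cL_{aa}F|\le N^{C\delta}\Delta\quad(n\ge0).
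\end{equation}
For arbitrary $H$ and $H'$ both quantities are at most $N^C$. If both matrices satisfy Lemma \ref{lem:reg} (i), then
\begin{equation}\label{shift}
\sum_cR\,\partial_{cc}F=0 .
\end{equation}
\end{lemma}

\begin{proof}
The components of $X$ are built from $\cN_\eta(E)$, $\cN_\eta'(E')$, and
\[
T:=\eta^2\tr\bigl(\im G(E+\ii\eta)\im G'(E'+\ii\eta)\bigr).
\]
(Here $\cN'_\eta$ is the counting function of $H'$.) The operations used are composition with $\chi$ or $\chi'$, multiplication, and integration over $I$ against a measure of total mass at most $N^{C\delta}$. Since $|\im G_{ab}|\le\max_c\im G_{cc}$, we have $|T|\le N^{C\delta}(\eta N\Psi)^2\le N^{C\delta}$. It therefore suffices to prove \eqref{der} with $\cN_\eta(E)$ and $T$ in place of $F$.

The derivative of $\cN_\eta(E)$ in a direction $A$ is $-\frac1\pi\tr A\im G$. Hence every derivative of $\cN_\eta(E)$ is a sum of imaginary parts of products of entries of $G$, and is bounded by $N^{C\delta}\Psi$.

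Next, let $G_1,\dots,G_m$ be resolvents of $H$ or $H'$ at points of $I\pm\ii\eta$. For $m\ge2$ the Cauchy--Schwarz inequality gives
\begin{equation}\label{chain}
|(G_1\cdots G_m)_{ab}|\le\|G_1^*e_a\|\,\eta^{2-m}\,\|G_me_b\|\le N^{C\delta}\Psi\eta^{1-m}.
\end{equation}
Every derivative of $\tr G_1G_2$ is a sum of products of such entries, whose lengths $m_i\ge1$ satisfy $\sum_i(m_i-1)=2$. This proves the first bound for $T$.

Let $P=e_ae_a^T$. From $(H-\gamma)G=1+(z-\gamma)G$ we get
\[
\cL_{aa}\cN_\eta(E)=-\frac2\pi\im\bigl((z-\gamma)G_{aa}\bigr),\qquad\cL_{aa}G=-GP-PG-2(z-\gamma)GPG .
\]
Thus $\cL_{aa}T$ is a bounded linear combination of terms $\eta^2(G_1G_2)_{aa}$ and $\eta^2(z_1-\gamma)(G_1G_2G_1)_{aa}$. Since $|z-\gamma|\le2\omega$, the second bound follows from \eqref{chain}. The bound $N^C$ follows from the same formulas and $\|G\|\le\eta^{-1}$.

Finally, the integrands in \eqref{reg} depend on $H$ and $E$ only through $H-E$. On the open set defined by Lemma \ref{lem:reg} (i), a small shift $H\mapsto H+c$ therefore adds $c$ to each $\tilde\lambda_j$ and does not change $\Pi_j$. This gives \eqref{shift}.
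\end{proof}

\subsection{Cancellation of the third and fourth cumulants}

Take the two pairs in Proposition \ref{prop:gfc} to be independent, and interpolate between them by
\[
e^{-\tau/2}(H,H^{(p)})+\sqrt{1-e^{-\tau}}\,(V(0),V(t)),\qquad\tau\ge0.
\]
For the rest of this section $(H,H')$ denotes this pair, and all estimates are uniform in $\tau$. Both components are Wigner matrices, with a diagonal variance depending on $\tau$, so Section \ref{sec:reg} applies to them.

The vectors $\zeta_{ab}=(h_{ab},w_{ab})$, $a\le b$, are independent. For $a\ne b$ their covariance is the same for all $\tau$:
\begin{equation}\label{cov}
\E h_{ab}^2=\frac1N,\qquad\E h_{ab}w_{ab}=-\frac pN,\qquad\E w_{ab}^2=\frac{2p}N .
\end{equation}
For all $a,b$, a joint cumulant of $\zeta_{ab}$ of order $n$ is $O(N^{-n/2})$. It is $O(pN^{-n/2})$ if it involves $w_{ab}$, because at $\tau=0$ the variable $w_{ab}$ vanishes unless the entry is resampled.

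We use the cumulant expansion (see e.g.\ \cite{HK}). For $\zeta=\zeta_{ab}$ and smooth $f$, Taylor's formula gives
\begin{equation}\label{cum}
\E\,\zeta_if(\zeta)=\sum_{n=1}^{n_0}\frac1{n!}\sum_{j_1,\dots,j_n}\mathrm{cum}(\zeta_i,\zeta_{j_1},\dots,\zeta_{j_n})\,\E\,\partial_{j_1}\!\cdots\partial_{j_n}f(\zeta)+\mathcal R,
\end{equation}
where, for every fixed $D$,
\[
|\mathcal R|\le CN^{-(n_0+2)/2}\sup_{|x|\le N^{-1/2+\delta}}|\nabla^{n_0+1}f(x)|+N^{-D}\max_{n\le n_0+1}\|\nabla^nf\|_\infty .
\]
We apply it, conditionally on the other entries, to derivatives of $F$. With high probability all matrices in the first supremum are good. By Lemma \ref{lem:der}, the expected remainder is then $O(N^{-(n_0+2)/2+C\delta})$.

A \emph{monomial} is a product $R$ of unprimed operators $\partial_{cd}$, and we write $[R]:=\E RF$. Let $R^{b\to a}$ be the sum, over all occurrences of the index $b$ in $R$, of the monomials obtained by changing that one occurrence to $a$. In particular $R^{a\to a}=n_a(R)R$, where $n_a(R)$ is the number of occurrences of $a$.

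\begin{lemma}\label{lem:cancel}
For $a\ne b$,
\[
|[\partial_{ab}^3]|\le N^{-5/6+C\delta},\qquad|[\partial_{aa}^2]|+|[\partial_{ab}^4]|\le N^{-1/3+C\delta}.
\]
\end{lemma}

\begin{proof}
All monomials $R$ to which we apply the following identities have degree at most six. We have $[\partial_{cd},\cL_{ab}]=\delta_{cb}\partial_{ad}+\delta_{db}\partial_{ac}$, where the brackets denote the commutator. Hence
\[
R\cL_{ab}F=\cL_{ab}RF+R^{b\to a}F.
\]
Expand $\E\cL_{ab}RF$ using \eqref{cum} with $n_0=2$ in each $\zeta_{bc}$. The term $c=b$ and the remainders contribute $O(N^{-1+C\delta})$. The third cumulants involving $w_{bc}$ contribute $O(pN^{-1/2+C\delta})$. Using \eqref{cov} and $p\le CN^{-1/3+\delta}$, we find
\begin{equation}\label{master}
\E R\cL_{ab}F=[R^{b\to a}]-\gamma[\partial_{ab}R]+\frac1N\sum_c\E Q^c_{ab}RF+O\Bigl(N^{-3/2}\sum_c|[\partial_{bc}^2\partial_{ac}R]|+N^{-5/6+C\delta}\Bigr),
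\end{equation}
where
\[
Q^c_{ab}=\partial_{ac}\partial_{bc}-p\,\partial'_{ac}\partial_{bc}-p\,\partial_{ac}\partial'_{bc}+2p\,\partial'_{ac}\partial'_{bc}.
\]
The operator $Q^c_{ab}$ is symmetric in $a$ and $b$. Subtracting \eqref{master} with $a$ and $b$ exchanged, and using \eqref{rot}, we obtain
\begin{equation}\label{wick}
[R^{b\to a}]-[R^{a\to b}]=O\Bigl(N^{-3/2}\sum_c\bigl(|[\partial_{bc}^2\partial_{ac}R]|+|[\partial_{ac}^2\partial_{bc}R]|\bigr)+N^{-5/6+C\delta}\Bigr).
\end{equation}
By \eqref{der}, the right-hand side is always $O(N^{-1/2+C\delta})$.

\emph{Odd indices.} Suppose that $a$ occurs once or three times in a monomial $R_0$. Let $R$ be obtained from $R_0$ by changing one occurrence of $a$ to a new index $b$. Then $R^{b\to a}=R_0$. If $a$ occurs once in $R_0$, then $R^{a\to b}=0$. If it occurs three times, then $R^{a\to b}$ is a sum of two monomials in which $a$ occurs once. Hence \eqref{wick} gives $[R_0]=O(N^{-1/2+C\delta})$.

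We now improve this bound. For all but boundedly many $c$, the index $c$ occurs three times in the monomials on the right-hand side of \eqref{wick}. For $R$ of degree three, that side is therefore $O(N^{-5/6+C\delta})$. Repeating the argument with $R_0=\partial_{ab}^3$ proves the first claim.

\emph{Even indices.} Write $\approx$ for equality up to $O(N^{-1/3+C\delta})$, and let $a,b,c$ be distinct. Apply \eqref{wick} to a monomial containing each of two given indices exactly once. This shows that an index occurring exactly twice may be replaced with any new index. It may therefore also be averaged over $\{1,\dots,N\}$. Thus, if $c$ does not occur in $R$, then \eqref{shift} and Lemma \ref{lem:reg} give
\begin{equation}\label{T}
[\partial_{cc}R]\approx0 .
\end{equation}
Under the same condition, \eqref{master} with $b=a$ and the second bound in \eqref{der} give
\begin{equation}\label{L}
[\partial_{ac}^2R]\approx\gamma[\partial_{aa}R]-n_a(R)[R].
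\end{equation}
These relations determine the terms we need. First, $[\partial_{aa}]\approx0$ by \eqref{T}. Next, $[\partial_{ab}^2]\approx0$ by \eqref{L} with $R=1$. From \eqref{wick} with $R=\partial_{ab}\partial_{aa}$, and from \eqref{T}, we get
\[
[\partial_{aa}^2]\approx[\partial_{bb}\partial_{aa}]+2[\partial_{ab}^2]\approx0 .
\]
Two more applications of \eqref{L} yield
\[
[\partial_{ab}^2\partial_{aa}]\approx\gamma[\partial_{aa}^2]-2[\partial_{aa}]\approx0,\qquad
[\partial_{ac}^2\partial_{ab}^2]\approx\gamma[\partial_{aa}\partial_{ab}^2]-2[\partial_{ab}^2]\approx0 .
\]
Finally, \eqref{wick} for the indices $b,c$ and $R=\partial_{ac}\partial_{ab}^3$ gives $[\partial_{ab}^4]\approx3[\partial_{ac}^2\partial_{ab}^2]\approx0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gfc}]
Let $\nabla_{ab}$ be the gradient in $\zeta_{ab}$, and let $\Sigma_{ab}$ be the covariance of $\zeta_{ab}$ for the Gaussian pair. The interpolation has the marginals of an Ornstein--Uhlenbeck process, so
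\[
2\,\frac{\dd}{\dd\tau}\E F=\sum_{a\le b}\E\bigl(\nabla_{ab}\cdot\Sigma_{ab}\nabla_{ab}-\zeta_{ab}\cdot\nabla_{ab}\bigr)F .
\]
Expand the last term using \eqref{cum} with $n_0=3$. The second-order terms with $a\ne b$ cancel by \eqref{cov}. The remainders, and the diagonal terms of order three and four, sum to $O(N^{-1/2+C\delta})$. By \eqref{der}, the remaining cumulants that involve $w_{ab}$ contribute at most
\[
N^{C\delta}\,pN^{1/2}\Psi\le N^{C\delta}N^{1/2}\Delta\le N^{-1/6+C\delta}.
\]
What is left is bounded by
\[
\frac CN\sum_a|[\partial_{aa}^2]|+\frac C{N^{3/2}}\sum_{a<b}|[\partial_{ab}^3]|+\frac C{N^2}\sum_{a<b}|[\partial_{ab}^4]|\le N^{-1/3+C\delta},
\]
by Lemma \ref{lem:cancel}. Integrate over $0\le\tau\le(\log N)^2$. At the final time, $\E F$ differs from its Gaussian value by $O(N^{-1})$, since the derivatives of $F$ are bounded by $N^C$.
\end{proof}

\section{The Gaussian model}\label{sec:goe}

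Throughout this section $\alpha\le(N+1)/2$. For $j\in J:=\{1-\alpha,\dots,N-\alpha\}$ set
\[
x_j(s):=\lambda_{\alpha+j}(V(\kappa s))/\Delta,\qquad y_j:=x_j-x_0,\qquad c_{jl}:=(x_j-x_l)^{-2}\quad(j\ne l).
\]
Then $x$ is the stationary reversible solution of \eqref{dbm}. Fix $i\in J$ and choose the eigenvectors continuously in time. By \cite[Theorem 2.3]{BY}, the overlaps $v_j(s)=\langle u_{\alpha+i}(V(0)),u_{\alpha+j}(V(\kappa s))\rangle$ solve
\begin{equation}\label{flow}
\dd v_j=\sum_{l\in J\setminus\{j\}}\frac{v_l}{x_j-x_l}\,\dd B_{jl}-\frac12\sum_{l\in J\setminus\{j\}}c_{jl}\,v_j\,\dd s,\qquad v_j(0)=\delta_{ij}.
\end{equation}
Here $B_{jl}=B_{lj}$, $j<l$, are independent standard Brownian motions, independent of $x$.

By \eqref{gapbounds} we have $\E|y_l|\ge c|l|^{2/3}$. Together with log-concavity, \eqref{gapbounds} therefore gives
\begin{equation}\label{y}
\P(|y_l|\le\e|l|^{2/3})\le C\e^2\ \ (l\ne0),\qquad\sum_{l\ne0}\E|y_l|^{-7/4}\le C,\qquad\E y_l^2\le Cl^2\ \ (0\le l\le N/4).
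\end{equation}

We also use the forward--backward decomposition of Lyons and Zheng \cite{LZ}. Let $f$ be smooth with bounded gradient. Apply It\^o's formula to $f(x)$ and to its time reversal on $[0,s]$, and subtract. The drifts cancel, and $f(x(r))-f(x(0))$ is expressed through two martingales with quadratic variation $2\int|\nabla f|^2$. The Burkholder--Davis--Gundy inequality gives, for $q\ge2$,
\begin{equation}\label{LZ}
\E\sup_{r\le s}|f(x(r))-f(x(0))|^q\le C_qs^{q/2}\,\E|\nabla f(x)|^q .
\end{equation}

\subsection{The threshold}

Let $\Phi^N(s):=\E v_0(s)^2$ with $i=0$. Expanding $u_\alpha u_\alpha^T$ in Hermite polynomials shows that $\Phi^N(s)=\sum_{n\ge0}b_ne^{-n\kappa s/2}$ with $b_n\ge0$. Thus $\Phi^N$ is completely monotone. The gradient of $\lambda_\alpha$ is $u_\alpha u_\alpha^T$, so the Hermite expansion of $\lambda_\alpha$ gives the covariance identity used in \cite{Cha}:
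\begin{equation}\label{cha}
\E(x_0(s)-x_0(0))^2=2\int_0^se^{-\kappa r/2}\,\Phi^N(r)\,\dd r .
\end{equation}

\begin{lemma}\label{lem:thr}
For $0<s\le1/\kappa$ we have $1-Cs^{1/2}\le\Phi^N(s)\le Cs^{-1/3}$.
\end{lemma}

\begin{proof}
For the lower bound we may assume $s\le1$. By It\^o's formula, $p_j=\E[v_j^2\,|\,x]$ satisfies $\dot p_j=\sum_{l\ne j}c_{jl}(p_l-p_j)$. Hence
\[
1-p_0(s)\le\int_0^s\sum_{l\ne0}y_l(r)^{-2}\,\dd r.
\]
By \eqref{y} and \eqref{LZ}, we have $|y_l(r)|\ge\e$ for all $l\ne0$ and $r\le s$, outside an event of probability $C\e^2+Cs\e^{-2}$. Off that event, $y_l^{-2}\le\e^{-1/4}|y_l|^{-7/4}$. Therefore
\[
1-\Phi^N(s)\le C(\e^2+s\e^{-2}+s\e^{-1/4}),
\]
and we choose $\e=s^{1/4}$.

For the upper bound we may assume $s\ge1$. Let $M=\lceil s^{1/3}\rceil$ and $\bar x=M^{-1}\sum_{j=0}^{M-1}x_j$. Then $|\nabla\bar x|^2=1/M$ and $|\bar x-x_0|\le y_M$. By \eqref{cha}, the monotonicity of $\Phi^N$, \eqref{LZ}, and \eqref{y},
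\[
s\,\Phi^N(s)\le C\,\E(x_0(s)-x_0(0))^2\le C(s/M+M^2)\le Cs^{2/3}.\qedhere
\]
\end{proof}

\subsection{The scaling limit}

We first show that distant eigenvalues have little effect on \eqref{flow}. Let $J_K=J\cap[-K,K]$ with $K\ge|i|+1$. Let $v^K$ solve \eqref{flow} with $J$ replaced by $J_K$, using the same $x$ and $B_{jl}$, and extend it by zero. Both $v$ and $v^K$ are unit vectors.

\begin{lemma}\label{lem:local}
For fixed $i$ and $s_0$, and all $s\le s_0$, we have $\E\|v(s)-v^K(s)\|^2\le C(K^{-1/8}+\kappa)$.
\end{lemma}

\begin{proof}
For $j\in J_K$ let $q_j=\E[v_jv_j^K\,|\,x]$. It\^o's formula gives
\[
\dot q_j=\sum_{l\in J_K\setminus\{j\}}c_{jl}(q_l-q_j)-\frac12q_j\sum_{l\in J\setminus J_K}c_{jl},\qquad q_j(0)=\delta_{ij}.
\]
Thus $q$ is nonnegative and adapted to $x$, and $\sum_jq_j\le1$. Moreover, $\E\|v-v^K\|^2=2-2\E\sum_jq_j$.

Let $L=K^{1/2}$. Choose a smooth function $0\le\phi\le1$ that equals $1$ on $[-L/2,L/2]$, vanishes outside $[-L,L]$, and satisfies $|\phi'|\le C/L$ and $|\phi''|\le C/L^2$. Let $\tau$ be the first time at which $|y_l|\le L$ for some $l\in J\setminus J_K$. Since the particles are ordered, only $l=\pm(K+1)$ matter. Hence \eqref{y} and \eqref{LZ} give $\P(\tau\le s_0)\le CK^{-1/3}$.

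Set $Z=\sum_{j\in J_K}\phi(y_j)q_j$. Before time $\tau$, the drift of $Z$ is at least $\sum_jq_jD_j$, where
\[
D_j=\sum_{l\ne j}\frac{\phi(y_l)-\phi(y_j)}{(y_l-y_j)^2}+\phi'(y_j)\Bigl(\sum_{l\ne j}\frac1{y_j-y_l}+\sum_{l\ne0}\frac1{y_l}-\frac\kappa2y_j\Bigr)+2\phi''(y_j)
\]
and the sums run over $J$. If $|y_j|\ge L$ then $D_j\ge0$.

Suppose that $|y_j|<L$. For $|y_l|\le2L$, the terms of the first two sums combine to $O(L^{-2})$ by Taylor's formula, and the term of the third sum is $O(L^{-1}|y_l|^{-1})$. For $|y_l|>2L$, the term of the first sum is $O(y_l^{-2})$, and the terms of the other two sums combine to $O(y_l^{-2})$. Consequently,
\[
D_j\ge-C\Bigl(\kappa+L^{-2}+\sum_{l\ne0}\frac1{|y_l|(|y_l|+L)}\Bigr)\ge-C\kappa-CL^{-1/4}\Bigl(1+\sum_{l\ne0}|y_l|^{-7/4}\Bigr).
\]
By \eqref{gapbounds} and Markov's inequality, $\E Z(0)=\E\phi(y_i(0))\ge1-C/L$. The martingale part of $Z$ has a bounded integrand. Using \eqref{y} and stationarity, we conclude that
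\[
\E\sum_jq_j(s)\ge\E Z(s\wedge\tau)-\P(\tau\le s)\ge1-C(\kappa+L^{-1/4}).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:env}
Suppose that $\alpha\to\mathfrak a$. For fixed $K$ and $s_0$, the process $(y_j(s))_{j\in J_K,\,s\le s_0}$ converges in law in the uniform topology. The limit depends only on $\mathfrak a$, and its paths almost surely do not collide.
\end{lemma}

\begin{proof}
Tightness follows from \eqref{gapbounds}, \eqref{LZ} with $q=4$, and Kolmogorov's criterion.

To exclude collisions, apply \eqref{LZ} to $\psi(g_j)$. Here $\psi$ is smooth, equals $1$ on $(0,\e^2]$ and $0$ on $[\e,\infty)$, and satisfies $|\psi'(g)|\le C/(g|\log\e|)$. The bound $\P(g_j\le g)\le Cg^2$ implies $\E\psi'(g_j)^2\le C/|\log\e|$. Hence, uniformly in $N$,
\[
\P\Bigl(\inf_{s\le s_0}g_j(s)<\e^2\Bigr)\le C\e^2+C/|\log\e| ,
\]
and this estimate passes to every limit point.

It remains to prove convergence of the finite-dimensional distributions. For $\mathfrak a<\infty$ this is (G3), because $N^{2/3}\Delta$ and $N^{1/3}\kappa$ converge to positive constants.

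Let $\mathfrak a=\infty$. For a fixed finite integer interval $A$, let $x^A$ solve \eqref{dbm} on $A$ with $\kappa=0$, with the same initial data and Brownian motions as $x$. By Lemma \ref{lem:mono}, $g_j\le g_j^A\le g_j^{A'}$ whenever $\{j,j+1\}\subset A'\subset A$. Given $x(0)$, the process $x^A$ is the eigenvalue process of $\mathrm{diag}(x_j(0))_{j\in A}+Z(s)$, where $Z$ is a symmetric matrix Brownian motion. By Lemma \ref{lem:gaps}, its gaps therefore converge in law, and their expectations converge. Applying that lemma at shifted indices shows that, up to relabelling, the limit depends on $A$ only through its length.

Fix $j$ and $n$, and let $A\supset\{j-n,\dots,j+n\}$. Compare $A$ with the $n$ intervals $A_l=\{j-l,\dots,j-l+n\}$, $0\le l<n$. As $l$ varies, the gap $j$ takes each of the $n$ positions in $A_l$ once. With $A_*=\{0,\dots,n\}$ we thus have
\[
n\lim_N\E g_j^A(s)\le\sum_{l=0}^{n-1}\lim_N\E g_j^{A_l}(s)=\lim_N\E\bigl(x^{A_*}_n(s)-x_0^{A_*}(s)\bigr)\le n+C\sqrt{sn}.
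\]
The last step uses Weyl's inequality, $\E y_n\to n$, and $\E\|Z(s)\|\le C\sqrt{sn}$. On the other hand, $\E g_j(s)\to1$ by stationarity. Since $g_j\le g_j^A$, it follows that
\[
\limsup_N\E|g_j^A(s)-g_j(s)|\le C\sqrt{s/n}.
\]
Letting $A\uparrow\mathbb Z$ proves the convergence. The limit is expressed through $(\xi_j)$ and $Z$ alone.
\end{proof}

\begin{proposition}\label{prop:limit}
If $\alpha\to\mathfrak a$ and $s_N\to s\in(0,\infty)$, then the finite-dimensional distributions of $\bigl(\langle u_{\alpha+i}(V(0)),u_{\alpha+j}(V(\kappa s_N))\rangle^2\bigr)_{i,j}$ converge to a limit that depends only on $\mathfrak a$ and $s$.
\end{proposition}

\begin{proof}
Fix $K$. Given $(y_j)_{j\in J_K}$, the equation for $v^K$ is a finite linear equation. Its coefficients are bounded and depend continuously on any family of non-colliding paths. By Gr\"onwall's inequality, the solutions for the finitely many initial conditions $i$ depend continuously in $L^2$ on these paths and on the final time. By Lemma \ref{lem:env}, they converge jointly in law. Lemma \ref{lem:local} and $\kappa\to0$ allow us to let $K\to\infty$.
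\end{proof}

\section{Proofs of Theorems \ref{thm:threshold} and \ref{thm:window}}\label{sec:end}

It remains to pass from independent resampling to resampling exactly $k$ entries. Let $n=N(N+1)/2$ and $\mathfrak m(k)=\E\langle u_\alpha,u_\alpha^{[k]}\rangle^2$. Write $u_\alpha u_\alpha^T=\sum_TP_T$ for the Efron--Stein decomposition, where $T$ ranges over sets of positions. Then
\[
\mathfrak m(k)=\sum_T\E\tr P_T^2\cdot\P(T\text{ contains none of the first $k$ positions}).
\]
Hence $\mathfrak m$ is nonincreasing.

Let $p=k/n$, and let $b$ be an independent binomial random variable with parameters $(n,p)$. Then $(H,H^{[b]})$ has the law of $(H,H^{(p)})$. If $k\le N^\delta k_\alpha$, then $p\le N^\delta\kappa$, and the number $s_N$ defined by $e^{-\kappa s_N/2}=1-p$ satisfies
\begin{equation}\label{s}
s_N=(1+o(1))\,k/k_\alpha,\qquad\kappa s_N=o(1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
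Suppose that $k\le N^\delta k_\alpha$. Theorem \ref{thm:comp} gives $\E\,\mathfrak m(b)=\Phi^N(s_N)+O(N^{-\delta})$. The integer mean $k$ is a median of $b$. By monotonicity,
\[
\mathfrak m(k)\le2\,\E\,\mathfrak m(b),\qquad1-\mathfrak m(k)\le2\bigl(1-\E\,\mathfrak m(b)\bigr).
\]
The claim follows from Lemma \ref{lem:thr} and \eqref{s}. For $k>N^\delta k_\alpha$, the lower bound is trivial, and the upper bound follows from $\mathfrak m(k)\le\mathfrak m(\lfloor N^\delta k_\alpha\rfloor)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:window}]
By Theorem \ref{thm:comp}, \eqref{s}, and Proposition \ref{prop:limit}, the claimed convergence holds with $H^{[b]}$ in place of $H^{[k]}$. Given $b$, the pair $(H^{[k]},H^{[b]})$ has the law of $(H,H^{[|b-k|]})$. With probability $1-o(1)$ we have $|b-k|\le k^{2/3}=o(k_\alpha)$. Theorem \ref{thm:threshold} therefore shows that $\langle u^{[k]}_{\alpha+j},u^{[b]}_{\alpha+j}\rangle^2\to1$ in probability for each fixed $j$. So $H^{[b]}$ may be replaced with $H^{[k]}$.

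The function $\Phi_{\mathfrak a}$ is the pointwise limit of the completely monotone functions $\Phi^N$, and is therefore completely monotone. Lemma \ref{lem:thr} gives $\Phi_{\mathfrak a}(0+)=1$ and $\Phi_{\mathfrak a}(\infty)=0$. By Bernstein's theorem, $\Phi_{\mathfrak a}$ is the Laplace transform of a probability measure on $(0,\infty)$.
\end{proof}

To prove Corollary \ref{cor}, pass to a subsequence along which $\hat\alpha$ and $k/k_\alpha$ converge in $[0,\infty]$. By the two theorems, $\mathfrak m(k)$ tends to $1$, to a number in $(0,1)$, or to $0$, according to whether the limit of $k/k_\alpha$ is zero, positive and finite, or infinite.

Finally, \eqref{airy} follows by letting $N\to\infty$ in \eqref{cha}. The left-hand side converges by (G3), since \eqref{LZ} with $q=4$ gives uniform integrability. The right-hand side converges to $2\int_0^s\Phi_{\mathfrak a}$, whose integrand is continuous. It remains to differentiate and to use $\kappa s_N=(1+o(1))\,4k/N^2$.

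\end{document}
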